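\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{An open set of convex bodies whose densest packings are lattice packings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
G.~Fejes T\'oth proved that a planar convex body which is typical in the sense of Baire category can be packed more densely by congruent copies than by any lattice. The same has been conjectured in higher dimensions. We show that this conjecture is false in every dimension $d\ge 5$: there is a nonempty open set of $d$-dimensional convex bodies for which no packing of congruent copies is denser than the best lattice packing. Each of these bodies has only one densest periodic packing, and in it every body has exactly $2d^2$ neighbours. Whether a lattice packs a body depends only on the difference body. We use the freedom which this leaves to place a vertex opposite a facet at each contact, in such a way that rotated and reflected copies are at a disadvantage.

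\vspace{2mm}

\noindent {\it Mathematics subject classification} (2020): Primary 52C17, Secondary 52A20, 52C25, 54E52
\end{abstract}

\section{Introduction}

For a convex body $K$ in $\R^d$, let $\delta(K)$ be the largest density of a packing of congruent copies of $K$, and let $\delta_L(K)$ be the largest density of a lattice packing of $K$. The two numbers agree for centrally symmetric planar bodies, by a theorem of L.~Fejes T\'oth \cite{LFT50}, and for balls of dimensions $3$, $8$ and $24$ \cite{Hal05,Via17,CKMRV17}. They differ for some ellipsoids in each dimension $d\ge3$, as Bezdek and Kuperberg \cite{BK91} found. In the plane, equality is exceptional from the viewpoint of Baire category: G.~Fejes T\'oth \cite{GFT95} proved that the planar convex bodies with $\delta(K)=\delta_L(K)$ form a nowhere dense set. The corresponding fact for coverings is due to G.~Fejes T\'oth and Zamfirescu \cite{FZ94}. It has been conjectured that these results extend to higher dimensions; see the discussion of the regularity of optimal arrangements in \cite{GFT17}.

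Our first theorem disproves the conjecture for packings.

\begin{Theorem}\label{T1}
For every $d\ge5$ there is a nonempty open set $\mathcal U$ of convex bodies in $\R^d$ such that $\delta(K)=\delta_L(K)$ for all $K\in\mathcal U$.
\end{Theorem}

The bodies with $\delta(K)>\delta_L(K)$ also form a nonempty open set, containing the space-filling simplices. Hence neither behaviour is typical for $d\ge5$. Being open, $\mathcal U$ contains smooth and strictly convex bodies. The optimal packings can be described.

\begin{Theorem}\label{T2}
The set $\mathcal U$ can be chosen so that each $K\in\mathcal U$ has, up to congruence, only one periodic packing of density $\delta(K)$. This is a lattice packing in which every body touches exactly $2d^2$ others.
\end{Theorem}

Gruber \cite{Gru86} showed that a typical convex body has at most $2d^2$ neighbours in any of its densest lattice packings. By Theorem \ref{T2}, his bound cannot be lowered for $d\ge5$. Our method needs $d^2$ pairs of contacts, while a lattice packing of a strictly convex body has at most $2^d-1$. The conjecture for $d=3,4$, and its counterpart for coverings, are not decided here.

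Following the work of B\'ar\'any and Schneider \cite{BS15} on typical bodies of constant width, we use the fact that prescribing the difference body $K-K$ is a linear condition, under which the boundary of $K-K$ is shared additively between opposite boundary points of $K$. They show that this sharing can be pushed to an extreme, with a piece of the difference body on one side and a vertex on the other, and that enough of this survives small perturbations to determine the typical behaviour. The lattices which pack $K$ are also determined by $K-K$. We fix a suitable polyhedral shape of the difference body near the contacts and distribute it in a similarly extreme way, so that at each contact a vertex faces a facet. For all nearby bodies, however irregular, the contact condition is then almost linear, with coefficients that we can prescribe. We also shift opposite facets by equal amounts. This leaves their distance unchanged, but makes it costly to replace a copy of $K$ by a copy of $-K$.

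Two further ingredients are classical. Positive stresses and first-order rigidity are the usual tools for proving local optimality of packings; see Connelly \cite{Con08}, and Kallus and Kusner \cite{KK16} for double lattice packings of polygons. Global bounds are commonly obtained by assigning a volume to each body and redistributing it among neighbours, as in \cite{Hal05}. We can combine the two because our bodies are close to a tile which admits only one tiling.

Section \ref{sec2} introduces this tile and some linear algebra. In Section \ref{sec3} we assign a volume to each member of a packing and expand it to second order. Section \ref{sec4} states a rigidity theorem, which provides the positions and directions of the contacts, and Section \ref{sec5} proves it. The bodies are constructed in Section \ref{sec6}, and Theorems \ref{T1} and \ref{T2} are proved in Section \ref{sec7}. A counting lemma is deferred to the Appendix.

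\section{Preliminaries}\label{sec2}

Throughout, $d\ge5$. The space $\K^d$ of convex bodies with interior points carries the Hausdorff metric $d_H$. We write $o$ for the origin, $I$ for the identity, and $v\otimes n$ for the linear map $x\mapsto\langle n,x\rangle v$. Congruent copies may be mirror images. We use the standard fact that $\delta(K)$ is the supremum of the densities of periodic packings of congruent copies of $K$.

\subsection*{The tile}

Identify $\R^d$ with the hyperplane $x_0+\dots+x_d=0$ of $\R^{d+1}$, and let $v_0,\dots,v_d$ be the orthogonal projections of the standard basis vectors. Their sum is $o$, and $v_1,\dots,v_d$ form a basis of the lattice $\Lambda=A_d^*$. Put $v_S=\sum_{k\in S}v_k$ and
$$V=\{v_S:\emptyset\ne S\subsetneq\{0,\dots,d\}\},\qquad V_0=V\cup\{o\}.$$
The Voronoi cell $P$ of $\Lambda$ is the permutohedron. We recall its properties (see \cite[Ch.~21]{CS99}). For each $v\in V$ it has a facet $F_v=P\cap(P+v)$ with centre $v/2$, and there are no other facets. It meets $P+\lambda$, $\lambda\in\Lambda$, only if $\lambda\in V_0$. The facets belonging to $v_S$ and $v_{S'}$ share a ridge, that is, a $(d-2)$-face, if and only if one of $S,S'$ properly contains the other, and this is equivalent to $v_S-v_{S'}\in V$. Each ridge lies in exactly three tiles. Since $\langle v_S,v_{S'}\rangle>0$ for $S\subset S'$, all dihedral angles of $P$ are obtuse.

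We now apply a linear map $T$, close to a multiple of $I$, to all these objects, and keep their names. We scale so that $\vol P=\det\Lambda=1$.

\begin{Lemma}\label{Ltile}
The map $T$ can be chosen so that $\pm I$ are the only isometries of $P$ and the following holds. If finitely many congruent copies of $P$ with disjoint interiors, one of which is $P$, cover a neighbourhood of $P$, then every $P+v$, $v\in V$, is among them.
\end{Lemma}

\begin{proof}
We keep the dihedral angles obtuse and impose two conditions.

(i) If an isometry maps a facet of $P$ onto a facet of $P$, then its linear part is $\pm I$ on the direction space of the first facet.

(ii) $2\theta+\theta'\ne2\pi$ for all dihedral angles $\theta,\theta'$ of $P$.

There are finitely many affine bijections between facets of the original permutohedron. If the linear part $L$ of one of them is not $\pm I$, then $Lx\ne\pm x$ for some $x$, and $\|TLx\|=\|Tx\|$ fails for almost all $T$. Also, $2\theta+\theta'$ is an analytic function on the connected set $\{\det T>0\}$, and it is less than $2\pi$ when $T$ makes $\theta$ acute. So (i) and (ii) hold for almost all $T$. By (i), the only isometries of $P$ are $\pm I$.

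Consider a covering as in the statement, and let $F=F_v$. Another copy $P'$ has a facet $F'$ which meets $F$ in a $(d-1)$-dimensional set. If $F'\ne F$, then a ridge in the boundary of one of these facets meets the relative interior of the other in a $(d-2)$-dimensional set. Near a generic point of this set, the copies containing the point are wedges or halfspaces with a common edge, and their angles add up to $2\pi$. One angle is $\pi$, one is less than $\pi$, and all exceed $\pi/2$, which is impossible. Thus $F'=F$.

By (i) and the central symmetry of $P$, the copy $P'$ is either $P+v$ or the mirror image of $P$ in the hyperplane of $F$. In the second case, $P$ and $P'$ have the same angle $\theta$ at a ridge in $F$. At a generic point of this ridge, the remaining angle $2\pi-2\theta<\pi$ is filled by a single copy, contrary to (ii).
\end{proof}

From now on $T$ is fixed. We write $P=\{x:\langle\xi_v,x\rangle\le1/2\text{ for }v\in V\}$, where $\langle\xi_v,v\rangle=1$. Let
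$$\A_0=\{v_S:1\le|S|\le2\},$$
and let $V_+\supset\A_0$ contain one vector from each pair $\pm v$ in $V$. The letters $c,C$ denote positive constants which depend only on $P$ and may change from line to line. The same applies to the constants implied by $O(\cdot)$.

\subsection*{Fields}

A {\em field} is a family $u=(t_\lambda,W_\lambda)_{\lambda\in\Lambda}$ of vectors $t_\lambda$ and skew-symmetric matrices $W_\lambda$. It describes the placements
\begin{equation}\label{place}
g_\lambda(x)=\lambda+t_\lambda+e^{W_\lambda}x,
\end{equation}
whose velocities at $u=0$ are $U_\lambda(x)=t_\lambda+W_\lambda(x-\lambda)$. The field is {\em normalized} if $t_o=o$ and $W_o=0$. It is {\em affine} if $W_\lambda=W$ and $t_\lambda=t+A\lambda$ for some $t$, $W$ and a linear map $A$. It is {\em rigid} if, in addition, $A=W$. We write $u_A=(A\lambda,0)_\lambda$, and
$$|u|=\max_{\lambda\in V_0}(\|t_\lambda\|+\|W_\lambda\|),\qquad |u|_R=\max_{\|\lambda\|\le R}(\|t_\lambda\|+\|W_\lambda\|).$$
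The shift $S_\mu$ replaces $\lambda$ by $\lambda+\mu$, and $D_k=S_{v_k}-{\rm id}$ for $k=1,\dots,d$.

A linear functional of $u$ is {\em local} if it involves only finitely many $\lambda$. The main example is
\begin{equation}\label{ell}
\ell(u;v,n,y)=\langle n,\;t_v-t_o+W_v(y-v)-W_oy\rangle .
\end{equation}
This is the rate at which the tiles at $o$ and $v$ separate at the point $y$ in direction $n$. On an affine field it equals $\langle n,(A-W)v\rangle$. It does not change if a multiple of $n$ is added to $y$.

The space of all fields is the algebraic dual of the space of local functionals. Hence we have the following {\em duality principle}: a local functional which vanishes on the common kernel of a family of local functionals is a finite linear combination of members of that family.

\begin{Lemma}\label{Ldiv}
{\rm (a)} If $D_1u,\dots,D_du$ are rigid, then $u$ is affine.

{\rm (b)} A local functional which vanishes on affine fields has the form $\sum_kL_k\circ D_k$, with local functionals $L_k$ that vanish on rigid fields.
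\end{Lemma}

\begin{proof}
(a) The field $S_\lambda u-u$ is rigid for each $\lambda\in\Lambda$, so it has the form $(t(\lambda)+W(\lambda)\mu,W(\lambda))_\mu$. Here $W(\lambda)$ is additive in $\lambda$. Since shifts commute, $W(\lambda)\mu=W(\mu)\lambda$. The trilinear form $\langle W(\lambda)\mu,\nu\rangle$ is symmetric in $\lambda,\mu$ and skew in $\mu,\nu$, hence zero. So $u$ is affine.

(b) This follows from (a) by the duality principle.
\end{proof}

\section{The volume assigned to a copy}\label{sec3}

Let $K$ be close to $P$, and consider a periodic packing of congruent copies of $K$. Write each member as $gK$ with an isometry $g$, respecting the periods. The same member is also $(g\circ(-I))(-K)$. Accordingly we associate with it two {\em sites}, namely $(g,+1)$ and $(g\circ(-I),-1)$. Thus a site $i=(g_i,s_i)$ stands for the member $g_i(s_iK)$. We call $s_i$ its {\em sign}. There are finitely many sites modulo the periods, and $\av$ denotes the average over them.

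Fix a small constant $\rho_0\in(0,1)$. For a site $i$ and $\lambda\in\Lambda$, there is at most one site $j$ such that $g_i^{-1}g_j$ has the form \eqref{place} with $\|t_\lambda\|+\|W_\lambda\|<\rho_0$. If it exists, we call it $i+\lambda$. This gives a partially defined normalized field $u^i$. Put
$$\rho_i=|u^i|,\qquad \rho_i^R=|u^i|_R,$$
with the value $\rho_0$ if one of the required sites does not exist. On a patch of given radius, $(i+\lambda)+\mu=i+(\lambda+\mu)$ holds if these deviations are small enough. Composing isometries along paths with steps in $V$, we find
\begin{equation}\label{chain}
\rho_i^R\le C_R\max\{\rho_j:\|g_j(o)-g_i(o)\|\le C_R\},
\end{equation}
where $C_R\ge1$ depends only on $P$ and $R$. The number of sites $j$ occurring here is bounded. We shall use this repeatedly: the average of a maximum of a nonnegative quantity over a bounded neighbourhood is at most a constant times the average of that quantity.

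Let $5\vartheta$ be the distance from $P$ to the union of the tiles $P+\lambda$, $\lambda\in\Lambda\setminus V_0$. Fix a smooth even function $\psi\ge0$ which is positive on $P$ and supported in the $\vartheta$-neighbourhood of $P$. Define
$$\psi_i=\psi\circ g_i^{-1},\qquad \varphi_i=\frac{\psi_i}{\sum_j\psi_j},\qquad \Phi_i=1+\int\varphi_i\Big(1-\sum_j\one_{g_jP}\Big)dx.$$
Here $\varphi_i=0$ where $\psi_i=0$, and the sums contain one site for each member. The two sites of a member give the same values.

Let a period cell contain $N$ members. The sum of the $\varphi_i$ is the indicator function of a set which contains all $g_jP$. Hence the sum of the $\Phi_i$ over the $N$ members is the volume of this set in the period cell. It follows that
\begin{equation}\label{dens}
\text{the density of the packing is at most }\vol K/\av\Phi .
\end{equation}

\begin{Lemma}\label{Lfar}
{\rm (a)} $\Phi_i\ge1-C\,d_H(K,P)$ for all sites.

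{\rm (b)} For each $\kappa'\in(0,\rho_0]$ there is $b>0$ such that $d_H(K,P)\le b$ and $\rho_i\ge\kappa'$ imply $\Phi_i\ge1+b$.
\end{Lemma}

\begin{proof}
Almost everywhere, $1-\sum_j\one_{g_jP}\ge-\sum_j\one_{g_j(P\setminus s_jK)}$. This gives (a).

If (b) fails, there are bodies converging to $P$, and sites in packings of them with $g_i={\rm id}$, $\rho_i\ge\kappa'$ and $\limsup\Phi_i\le1$. Along a subsequence, the members in a large ball converge to copies of $P$ with disjoint interiors. Since $\varphi_i\ge c\psi$, these copies cover $\{\psi>0\}$. Lemma \ref{Ltile} now gives $\rho_i\to0$, a contradiction.
\end{proof}

If $\rho_i$ and $d_H(K,P)$ are small, the members at $i+\lambda$, $\lambda\in V_0$, fill the $4\vartheta$-neighbourhood of $g_iP$ up to a small volume. No other member can then influence $\Phi_i$. Thus $\Phi_i=\Phi(u^i)$, where $\Phi$ is a fixed function of the restriction of a small normalized field to $V_0$. This function is smooth, as one sees by substituting $x=g_\lambda(x')$ in the integral over $g_\lambda P$. The computation leading to \eqref{dens} gives
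\begin{equation}\label{det}
\Phi(u_A)=\det(I+A)\qquad\text{for small }A.
\end{equation}

A {\em test} is a triple $e=(\lambda,v,z)$ with $v\in V_+$, with $\lambda,\lambda+v\in V_0$, and with $z$ in the relative interior of $F_v$. Its {\em gap}, and the linear part of the gap, are
$$\Gamma_e(u)=-\langle\xi_v,\;g_{\lambda+v}^{-1}g_\lambda(z)+v/2\rangle,\qquad \gamma_e(u)=\ell(S_\lambda u;v,\xi_v,z).$$

\begin{Lemma}\label{Lnear}
There are a finite set $\T$ of tests and weights $m_e>0$ with the following properties. For each admissible pair $(\lambda,v)$, the points $z$ occurring in $\T$ affinely span the hyperplane of $F_v$. The derivative of $\Phi$ at $0$ is $\sum_em_e\gamma_e$. For small normalized $u$,
\begin{equation}\label{second}
\Phi(u)-1\ge\sum_em_e\Gamma_e(u)+c|u|^2-C|u|\sum_e|\gamma_e(u)|.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\varphi^u$ be the weight function of the central tile. At $u=0$ the factor $1-\sum\one_{g_\lambda P}$ vanishes almost everywhere, so only the motion of the tiles contributes to the derivative. The derivative is therefore
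$$\sum_{(\lambda,v)}\frac1{\|\xi_v\|}\int_{F_v}\varphi^0(\lambda+z)\,\gamma_{(\lambda,v,z)}(u)\,dz .$$
Each of the facets $\lambda+F_v$ contains a ridge of $P$, so $\varphi^0$ is not identically zero on it. The measure $\|\xi_v\|^{-1}\varphi^0(\lambda+z)\,dz$ has its centroid in the relative interior of $F_v$. We replace it by a positive measure of the same mass and centroid, carried by finitely many relatively interior points which affinely span the hyperplane. This defines $\T$ and the $m_e$. The replacement does not affect the integrals of $\gamma_e$ and $\Gamma_e$, since both are affine in $z$.

The function $\Phi-1-\sum m_e\Gamma_e$ vanishes at $0$ together with its derivative. Let $q$ be its quadratic part. By Taylor's formula, it suffices to show that $q$ is positive definite on the space of normalized $u$, restricted to $V_0$, for which all $\gamma_e(u)$ vanish.

Take such a $u$, and place the tiles according to $\zeta u$, where $\zeta\to0$. Near their common facet, the hyperplanes of two adjacent tiles $\lambda$ and $\lambda+v$ differ by $O(\zeta^2)$. Replace the hyperplane of the tile $\lambda+v$ by that of the tile $\lambda$. After this has been done for all admissible pairs, the tiles have disjoint interiors, and the integral in the definition of $\Phi$ has decreased by $\sum m_e\Gamma_e(\zeta u)+o(\zeta^2)$. Thus $\zeta^2q(u)$ is, up to $o(\zeta^2)$, the integral of $\varphi^{\zeta u}$ over the set left uncovered by the modified tiles.

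Let $x$ be a relatively interior point of a ridge of $P$, lying in the tiles $o,\lambda,\mu$. In the normal plane of the ridge at $x$, the three modified tiles are wedges with angles less than $\pi$, separated by three lines. Orient these lines cyclically. Each wedge lies on the positive side of one line and on the negative side of another, so none of the wedges enters the triangle formed by the lines. The area of this triangle is $\zeta^2h(x)+o(\zeta^2)$, where $h\ge0$ is continuous, and $h(x)=0$ exactly if the lines remain concurrent to first order. In that case there is a vector $w$ such that each of $U_o(x)-w$, $U_\lambda(x)-w$, $U_\mu(x)-w$ is parallel to two independent facets through the ridge, and hence to the ridge. As $U_o=0$, it follows that $U_\lambda(x)$ is parallel to the ridge.

Suppose that $q(u)\le0$. Since $\varphi^0>0$ on $P$, we get $h=0$ on all ridges of $P$. For $v\in V$, the vector field $U_v$ is then tangent to every ridge contained in $F_v$. So it vanishes at all vertices of $F_v$. An infinitesimal isometry which vanishes on a hyperplane is zero. Hence $u=0$ on $V_0$.
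\end{proof}

For $v\in V_+$, let $\mu_v>0$ be the sum of the weights of the tests whose second entry is $v$.

The next lemma shows that certain linear terms cancel when they are summed over neighbouring sites. Let $\mathcal L$ be the finite-dimensional space of local functionals which involve only $V_0$ and vanish on affine fields. Apply Lemma \ref{Ldiv}(b) to a basis of $\mathcal L$. This yields, for each $L\in\mathcal L$, functionals $L_k$ with $\|L_k\|\le C\|L\|$. We fix $R$ so large that the ball of radius $R$ contains $V_0$ and all lattice points involved in the $L_k$ and the $L_k\circ S_{v_k}$.

\begin{Lemma}\label{Ltel}
If $L\in\mathcal L$, and if $\rho_i^R$ and the linear map $A$ are small, then
$$L(u^i)=\sum_{k=1}^d\big(L_k(u^{i+v_k})-L_k(u^i)\big)+O\Big(\|L\|\,(\rho_i^R+\|A\|)\,|u^i-u_A|_R\Big).$$
\end{Lemma}

\begin{proof}
The relevant part of $u^{i+v_k}$ is a smooth function of $u^i$. To first order it differs from $S_{v_k}u^i$ by a rigid field, which $L_k$ annihilates. So the error term is a smooth function of $u^i$ with zero derivative at $0$. It vanishes for $u^i=u_A$, because then $u^{i+v_k}=u_A$. The mean value theorem gives the estimate.
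\end{proof}

\section{A rigidity result for contacts}\label{sec4}

The contacts of our packing will correspond to the vectors $v$ of a set $\A\subset V_+$. Each contact has a normal $n_v$, a position $y_v$, and a number $a_v$ which determines the shift of the two facets involved. To record the signs of the sites, we supplement the field $u$ by a scalar field $\sigma=(\sigma_\lambda)$. We put
\begin{equation}\label{rows}
\ell_v(u,\sigma)=\ell(u;v,n_v,y_v)+a_v\langle n_v,v\rangle(\sigma_v-\sigma_o),\qquad G(u,\sigma)=\sum_{v\in\A}|\ell_v(u,\sigma)|.
\end{equation}

\begin{Theorem}\label{T3}
Let $\varepsilon>0$. There are a set $\A\subset V_+$ of $d^2$ elements, vectors $n_v$ with $\|n_v-\xi_v\|\le\varepsilon$ for $v\in V_+$, and, for $v\in\A$, numbers $|a_v|\le1$ and points $y_v$ with $\|y_v-v/2\|\le\varepsilon$ and $\langle n_v,y_v-v/2\rangle=0$, such that the following holds.

{\rm (a)} $\sum_{v\in V_+}\mu_v\,v\otimes(n_v-\xi_v)=0$.

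{\rm (b)} The maps $v\otimes n_v$, $v\in\A$, form a basis of the space of linear maps of $\R^d$, and $I=\sum_{v\in\A}\omega_v\,v\otimes n_v$ with all $\omega_v>0$.

{\rm (c)} There are $R',C'$ such that, for each normalized field $u$, each $\alpha>0$ and each $\sigma:\Lambda\to\{-\alpha,\alpha\}$,
$$|u|+\max_{v\in V}|\sigma_v-\sigma_o|\le C'\sum_{\|\lambda\|\le R'}G(S_\lambda u,S_\lambda\sigma).$$
\end{Theorem}

Parts (a) and (b) are equilibrium conditions for two systems of stresses. Part (c) says that the contacts in a bounded patch control translations, rotations and signs. We first choose $\A$.

\begin{Lemma}\label{Lbases}
There are $d+1$ pairwise disjoint bases $\mathcal B_0,\mathcal B_1,\dots,\mathcal B_d\subset V_+$ of $\R^d$ such that $\A:=\mathcal B_1\cup\dots\cup\mathcal B_d$ contains $\A_0$.
\end{Lemma}

\begin{proof}
We use two theorems of Edmonds \cite{Edm65}. A finite spanning set $X\subset\R^d$ contains $d$ disjoint bases if $|X\setminus E|\ge kd$ for every subspace $E$ of codimension $k$. A finite set $X$ is a union of $d$ independent sets if $|X\cap E|\le d\dim E$ for every subspace $E$. Moreover, the unions of $d$ independent sets are the independent sets of a matroid.

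The vectors $v_S$ with $|S|=3$ span $\R^d$, and they do not belong to $\pm\A_0$, as $d\ge5$. So we can choose a basis $\mathcal B_0\subset V_+\setminus\A_0$. In the basis $v_1,\dots,v_d$, the elements of $V_+$ are, up to sign, the nonzero $0$-$1$ vectors. A subspace $E$ of codimension $k\ge1$ contains at most $2^{d-k}-1$ of them. Hence
$$|(V_+\setminus\mathcal B_0)\setminus E|\ge2^d-2^{d-k}-d\ge kd.$$
The last inequality holds for $k=1$ and $k=d$, and therefore, by concavity, in between. So $V_+\setminus\mathcal B_0$ has rank $d^2$ in the union matroid.

We have $|\A_0|=(d+1)(d+2)/2\le d^2$. For $E$ of codimension $k\ge1$, Lemma \ref{Lcount}(a) in the Appendix gives
$$|\A_0\cap E|\le\tfrac12(d-k)(d+k+1)\le d(d-k).$$
So $\A_0$ is independent in the union matroid. It extends to a maximal independent subset $\A$ of $V_+\setminus\mathcal B_0$, and this is a union of $d$ disjoint bases.
\end{proof}

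\section{Proof of Theorem \ref{T3}}\label{sec5}

{\em The stresses.} Before $T$ was applied, the maps $v\otimes\xi_v$ were the orthogonal projections onto the lines $\R v$. Those with $v\in\A_0$ span the space of symmetric maps. Their sum is a positive multiple of $I$, since the permutations of coordinates act irreducibly. Giving small positive weights to the remaining $v\in\A$, and adjusting the weights on $\A_0$, we obtain $\omega_v^0>0$ with $\sum_{v\in\A}\omega_v^0\,v\otimes\xi_v=I$. This identity is not affected by $T$.

Consider the affine space of all $(n_v)_{v\in\A}$ with $\sum\omega_v^0\,v\otimes n_v=I$. Choose a basis $b_1,\dots,b_d$ of $\R^d$ such that $b_l=\sum_{v\in\mathcal B_l}c_vv$ with all $c_v\ne0$, and let $b_1^*,\dots,b_d^*$ be the dual basis. The vectors $n_v=(c_v/\omega_v^0)b_l^*$, $v\in\mathcal B_l$, give a point of this affine space for which the $v\otimes n_v$ form a basis. Since the determinant is a polynomial, such points are dense in the affine space. Condition (b) is open. Hence it holds on a nonempty open set of $(n_v)_{v\in\A}$ which has $(\xi_v)_{v\in\A}$ in its closure.

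Given $(n_v)_{v\in\A}$, put $n_v=\xi_v$ for $v\in V_+\setminus(\A\cup\mathcal B_0)$. Since $\mathcal B_0$ is a basis, (a) determines the $n_v$ with $v\in\mathcal B_0$, and they tend to $\xi_v$ when the others do. It remains to prove that (c) holds for a generic choice of the parameters $(n_v,y_v,a_v)_{v\in\A}$ satisfying (b). Afterwards, $y_v$ can be moved along $n_v$ into the required hyperplane without changing $\ell_v$.

\vspace{2mm}

{\em Exponential solutions.} We allow complex fields, and extend the scalar product bilinearly. Let $\chi:\Lambda\to\mathbb C^*$ be a homomorphism, and let $f=(t,W,\sigma)\ne0$ consist of a vector, a skew-symmetric matrix and a scalar. On the field $\lambda\mapsto\chi(\lambda)f$, the functional $\ell_v$ takes the value
\begin{equation}\label{symbol}
\big\langle n_v,\;(\chi(v)-1)(t+Wy_v+a_v\sigma v)-\chi(v)Wv\big\rangle .
\end{equation}
As a polynomial in $(n_v,y_v,a_v)$, this is identically zero if and only if $\chi(v)=1$ and $Wv=o$. We claim that, for generic parameters, the expressions \eqref{symbol} with $v\in\A$ have no common zero with $\chi\not\equiv1$ and $f\ne0$.

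For $B\subset\A$, let $Z_B$ be the constructible set of pairs $(\chi,[f])$, where $\chi\not\equiv1$ and $[f]$ is the projective class of $f$, for which
$$B=\{v\in\A:\chi(v)=1,\ Wv=o\}.$$
Suppose that $Z_B\ne\emptyset$, and let $k$ be the codimension of the span of $B$. Then $\chi$ varies in a group of dimension $k$, and $W$ in a space of dimension $k(k-1)/2$. Hence
$$\dim Z_B\le d+\tfrac12k(k+1).$$
On the other hand, $|\A\setminus B|\ge d+1+\frac12k(k+1)$, by Lemma \ref{Lcount}(a) if $k\ge1$ and by Lemma \ref{Lcount}(b) if $k=0$.

For a fixed point of $Z_B$, each $v\in\A\setminus B$ imposes a nontrivial equation on its own parameters. So the parameters for which some point of $Z_B$ is a common zero form a constructible set of codimension at least $|\A\setminus B|-\dim Z_B\ge1$. This proves the claim. We fix real parameters outside the Zariski closures of these finitely many sets, satisfying (a), (b) and the stated bounds.

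\vspace{2mm}

{\em All solutions.} The next step is familiar from the theory of overdetermined differential operators; compare \cite{Smi70}. Regard \eqref{symbol} as a matrix acting on $f$, whose entries are Laurent polynomials in $\chi(v_1),\dots,\chi(v_d)$. Its maximal minors have no common zero except $\chi\equiv1$. By the Nullstellensatz, there is an $N$ such that all $(\chi(v_k)-1)^N$ lie in the ideal of these minors. Cramer's rule then gives the following statement.

\begin{itemize}
\item[$(*)$] Each coordinate of $D_k^N(u,\sigma)$ at a given lattice point is a fixed finite linear combination of the numbers $\ell_v(S_\lambda u,S_\lambda\sigma)$, $v\in\A$, $\lambda\in\Lambda$.
\end{itemize}

Suppose that $\ell_v(S_\lambda u,0)=0$ for all $v$ and $\lambda$. By $(*)$, $u$ is a polynomial in $\lambda$. If $u$ is not rigid, repeated application of the $D_k$ leads to a solution $u'$ which is not rigid, while all $D_ku'$ are rigid. By Lemma \ref{Ldiv}(a), $u'$ is affine. It satisfies $\langle n_v,(A-W)v\rangle=0$ for $v\in\A$, so $A=W$ by (b). This contradiction shows that $u$ is rigid.

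By the duality principle, the coordinates of $t_v-t_o-W_ov$ and $W_v-W_o$, $v\in V$, are finite linear combinations of the functionals $\ell_{v'}(S_\lambda u,0)$, $v'\in\A$. For normalized $u$, this bounds $|u|$ by a constant times a finite sum of terms $G(S_\lambda u,S_\lambda\sigma)$ and $|\sigma_{\lambda+v_k}-\sigma_\lambda|$.

Finally, let $\sigma$ take the values $\pm\alpha$, and suppose that $\sigma_{\lambda+v_k}\ne\sigma_\lambda$. A nonconstant polynomial of degree less than $N$ takes the values $\pm\alpha$ at most $2N-2$ times. So the sequence $\sigma_{\lambda+jv_k}$, $0\le j\le2N$, is not given by such a polynomial. Hence $D_k^N\sigma\ne0$ at one of the points $\lambda+jv_k$, $0\le j\le N$, and its value there is an integer multiple of $\alpha$. By $(*)$, it follows that $|\sigma_{\lambda+v_k}-\sigma_\lambda|$ is at most a constant times a sum of terms $G(S_\mu u,S_\mu\sigma)$ with $\mu$ near $\lambda$. Together, these estimates give (c).\qed

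\section{Construction of the bodies}\label{sec6}

We use five small positive parameters, chosen in the order
$$\kappa,\quad\varepsilon,\quad\alpha,\quad\beta,\quad\eta .$$
The first two depend only on $P$. After $\varepsilon$ has been chosen, we fix the data of Theorem \ref{T3} and put $a_v=0$ for $v\in V_+\setminus\A$. Constants $c',C'$ may depend on these data, but not on $\alpha,\beta,\eta$. From now on, $o(1)$ denotes a quantity which can be made as small as we wish by choosing first $\alpha$, then $\beta$, then $\eta$ small enough. It is uniform over all bodies and packings considered. We assume that $\sqrt\beta<\alpha<\varepsilon$.

Put $h_v=\langle n_v,v\rangle/2$ and
$$Q=\{x:\,-h_v\le\langle n_v,x-\alpha a_vv\rangle\le h_v\text{ for }v\in V_+\}.$$
The upper and the lower inequality define the {\em upper} and the {\em lower facet} for $v$. If $v\in\A$, then $y_v+\alpha a_vv$ lies in the relative interior of the upper facet, and $y_v+\alpha a_vv-v$ lies in the relative interior of the lower one.

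Let $Q_\beta$ arise from $Q$ by tightening every inequality by $\beta$, except for the lower inequalities with $v\in\A$. Define
$$K_1={\rm conv}\big(Q_\beta\cup\{y_v+\alpha a_vv:v\in\A\}\big),\qquad \mathcal U=\{K\in\K^d:d_H(K,K_1)<\eta\}.$$
For $v\in\A$, the body $K_1$ has a vertex in direction $n_v$ and a facet in direction $-n_v$. Fix $K\in\mathcal U$. Then $d_H(K,Q)\le C\beta$ and $d_H(K,P)\le C\varepsilon$.

\begin{Lemma}\label{Llat}
There is a linear map $A$ with $\|A\|\le C'\eta$ such that the lattice $\Lambda_K=(I+A)\Lambda$ packs $K$, and $K$ touches $K+\lambda+A\lambda$ for $\lambda\ne o$ exactly if $\lambda\in\pm\A$. For $v\in\A$, every common point $p_v$ of $K$ and $K+v+Av$ satisfies $\|p_v-y_v\|=o(1)$.
\end{Lemma}

\begin{proof}
Near $v\in\A$, the gauge function of $K_1-K_1$ is $x\mapsto\langle n_v,x\rangle/\langle n_v,v\rangle$. The vectors $v\in V_+\setminus\A$ lie outside $K_1-K_1$, since the width of $K_1$ in direction $n_v$ has been reduced. So do the lattice vectors outside $V_0$, since $K_1$ is close to $P$.

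Let $\|\cdot\|_{K-K}$ be the gauge function of $K-K$. On a small ball about $0$, the continuous map
$$A\mapsto\big(\|v+Av\|_{K-K}-1\big)_{v\in\A}$$
differs by at most $C'\eta$ from a linear map, which is invertible by Theorem \ref{T3}(b). By Brouwer's theorem, it has a zero with $\|A\|\le C'\eta$. For small $\eta$, the vectors $\lambda+A\lambda$ with $\lambda\notin\pm\A\cup\{o\}$ remain outside $K-K$. The last assertion follows by compactness from $K_1\cap(K_1+v)=\{y_v+\alpha a_vv\}$.
\end{proof}

We fix this $A$ and write $\Delta=\det(I+A)$. Consider an arbitrary periodic packing of congruent copies of $K$. For a site $i$, put $\sigma^i_\lambda=\alpha s_{i+\lambda}$. We measure the deviation from the lattice packing, signs included, by
$$r_i=|u^i-u_A|+\max_{v\in V}|\sigma^i_v-\sigma^i_o|,\qquad r_i^R=|u^i-u_A|_R+\max_{\|\lambda\|\le R}|\sigma_\lambda^i-\sigma_o^i|.$$
Both are truncated at $\rho_0$, and they are set equal to $\rho_0$ if a required site does not exist. The analogue of \eqref{chain} holds for them. We also put $G_i=G(u^i-u_A,\sigma^i)$, with $G_i=0$ if this is not defined.

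We need two local estimates. The first holds on a fixed neighbourhood of the tiling, but it has an error of order $\beta$.

\begin{Lemma}\label{Lmid}
There are $L^1\in\mathcal L$ with $\|L^1\|\le C\varepsilon$ and numbers $\nu_e=O(1)$ such that, whenever $\rho_i<\kappa$,
$$\Phi_i-\Delta\ge c\rho_i^2+c'G_i+L^1(u^i)-\sum_{e=(\lambda,v,z)\in\T}\nu_e(\sigma^i_{\lambda+v}-\sigma^i_\lambda)-C\alpha r_i-C'\beta .$$
\end{Lemma}

\begin{proof}
Write $u=u^i$ and $\sigma=\sigma^i$. For a test $e=(\lambda,v,z)$, move $z$ along $v$ to the point $\tilde z$ with $\langle n_v,\tilde z\rangle=h_v$. Then $\|\tilde z-z\|\le C\varepsilon$. Put
\begin{align*}
\tilde\Gamma_e&=-\big\langle n_v,\;g_{\lambda+v}^{-1}g_\lambda(\tilde z+\sigma_\lambda a_vv)+v/2-\sigma_{\lambda+v}a_vv\big\rangle,\\
\tilde\gamma_e&=\ell(S_\lambda u;v,n_v,\tilde z)+2h_va_v(\sigma_{\lambda+v}-\sigma_\lambda).
\end{align*}
The point $\tilde z+\sigma_\lambda a_vv$ lies on the upper facet of $s_{i+\lambda}Q$. Its image under $g_{\lambda+v}^{-1}g_\lambda$ is close to $z-v$. Hence this image satisfies all the inequalities of $s_{i+\lambda+v}Q$ with a margin $c$, except possibly the lower one for $v$, which it violates by $\tilde\Gamma_e$. Since $d_H(K,Q)\le C\beta$ and the copies of $K$ do not overlap, we obtain
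\begin{equation}\label{nonov}
\tilde\Gamma_e\ge-C\beta .
\end{equation}
Taylor's formula gives
\begin{align}
\tilde\Gamma_e&=\tilde\gamma_e+O(|u|^2+\alpha|u|),\label{tay1}\\
\Gamma_e(u)&=\tilde\Gamma_e+\gamma_e(u)-\tilde\gamma_e+O(\varepsilon|u|^2+\alpha|u|),\label{tay2}
\end{align}
and we have $|\gamma_e(u)|\le|\tilde\gamma_e|+C\varepsilon|u|+C\alpha$.

By \eqref{nonov} and \eqref{tay1}, for each $b\in(0,1]$,
$$\tilde\Gamma_e\ge b|\tilde\gamma_e|-Cb|u|^2-C\alpha|u|-C\beta .$$
Insert this and \eqref{tay2} into \eqref{second}. Choose $b$ so small that the terms $Cb|u|^2$ use up at most half of $c|u|^2$, and then choose $\kappa$ and $\varepsilon$ small. The result is
$$\Phi_i-1\ge c|u|^2+c\sum_e|\tilde\gamma_e|+\sum_em_e\big(\gamma_e(u)-\tilde\gamma_e\big)-C\alpha|u|-C\beta .$$

Define
$$L^1(u)=\sum_em_e\big(\gamma_e(u)-\ell(S_\lambda u;v,n_v,\tilde z)\big),\qquad\nu_e=2m_eh_va_v.$$
By Theorem \ref{T3}(a), $L^1$ vanishes on affine fields. For $v\in\A$, the point $y_v$ is an affine combination of the points $\tilde z$ of the tests $(o,v,z)$. Hence $G_i\le C'\sum|\tilde\gamma_e|+C'\eta$. It remains to note that $|u|\le r_i+C'\eta$ and $|\Delta-1|\le C'\eta$.
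\end{proof}

The second estimate holds only very close to the lattice packing, and it is exact there. Its proof uses the vertex opposite the facet.

\begin{Lemma}\label{Lcalm}
There is $L^2\in\mathcal L$ with $\|L^2\|\le C'$ such that, whenever $s_i=1$ and $r_i\le\sqrt\beta$,
$$\Phi_i-\Delta\ge c'G_i+L^2(u^i)-o(1)\,r_i .$$
\end{Lemma}

\begin{proof}
Write $u=u^i$. Since $r_i<\alpha$, all sites $i+v$, $v\in V$, have sign $1$. Let $v\in\A$, and consider the points
$$x=g_v^{-1}(p_v),\qquad x_0=p_v-v-Av.$$
The point $x_0$ is on the boundary of $K$, and $x$ is not in the interior of $K$. So if $w$ is a subgradient at $x$ of the gauge function of $K$, then $\langle w,x-x_0\rangle\ge0$.

Both points are near $-v/2$, well inside the region where the gauge function of $K_1$ is linear with gradient a positive multiple of $-n_v$. Uniform convergence of convex functions to a linear function implies locally uniform convergence of their subgradients. Hence $w$ differs from that gradient by $o(1)$. Moreover, by Lemma \ref{Llat},
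$$x-x_0=-(t_v-Av)-W_v(y_v-v)+o(1)\,r_i .$$
It follows that $\ell_v(u-u_A,0)\ge-o(1)r_i$, and so
\begin{equation}\label{contact}
\ell_v(u-u_A,0)\ge|\ell_v(u-u_A,0)|-o(1)\,r_i .
\end{equation}

Let $L^2(u)=\sum_em_e\gamma_e(u)-\sum_{v\in\A}\omega_v\ell_v(u,0)$. Both sums vanish on rigid fields. On $u_B$, for any linear map $B$, both are equal to ${\rm tr}\,B$, by \eqref{det} and Theorem \ref{T3}(b). Thus $L^2\in\mathcal L$. Since $\Phi$ is smooth and $\Phi(u_A)=\Delta$,
$$\Phi_i-\Delta=\sum_{v\in\A}\omega_v\ell_v(u-u_A,0)+L^2(u)+o(1)\,r_i .$$
Now apply \eqref{contact}.
\end{proof}

\section{Proofs of the main results}\label{sec7}

Both theorems follow from a stability estimate.

\begin{Theorem}\label{T4}
If the parameters are small enough, then every periodic packing of congruent copies of a body $K\in\mathcal U$ satisfies
$$\av\Phi\ge\Delta+c'\av r .$$
\end{Theorem}

\begin{proof}
Put $M=\av r$. We denote by $|J|$ the proportion of the sites which belong to a periodic set $J$.

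\vspace{2mm}

{\em Step 1: choice of a threshold.} Let $p(\tau)=|\{i:r_i^R>\tau\}|$. Then
$$\int_\beta^{\sqrt\beta}\tau p(\tau)\,\frac{d\tau}\tau\le\av r^R\le CM .$$
So we can fix $\tau\in[\beta,\sqrt\beta]$ with
\begin{equation}\label{pig}
\tau p(\tau)\le\frac{CM}{|\log\beta|}=o(1)M .
\end{equation}
Divide the sites into the three classes
$$J_1=\{i:r_i^R\le\tau\},\qquad J_3=\{i:\rho_i^R\ge\kappa\},\qquad J_2=\text{all other sites}.$$
For small $\eta$, we have $\rho_i^R\le2\tau$ on $J_1$. Also, the signs are constant on the $R$-patch of a site in $J_1$. Let $J_1^\pm$ be the part of $J_1$ with sign $\pm1$.

Since $|J_2|+|J_3|=p(\tau)$, inequality \eqref{pig} has the following consequence. Errors of size at most $C'\tau$, occurring at sites within a bounded distance of $J_2\cup J_3$, contribute only $o(1)M$ to an average. We call such errors {\em negligible}. Put
$$X=\av(\rho^2\one_{J_2})+|J_3|,\qquad Y=\av\big(G\,\one_{J_2\cup J_1^+}\big).$$

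\vspace{2mm}

{\em Step 2: the classes $J_2$ and $J_3$.} By \eqref{chain}, each site of $J_3$ is within a bounded distance of a site $j$ with $\rho_j\ge\kappa/C_R$. Such a site is not in $J_1$. If it is in $J_2$, then Lemma \ref{Lmid} provides the term $c\rho_j^2$. If it is in $J_3$, then Lemma \ref{Lfar}(b) applies. Together with the terms $c\rho_i^2$ from the other sites of $J_2$, these contributions amount to at least $c_\kappa X$, where $c_\kappa>0$ depends only on $P$ and $\kappa$. At the remaining sites of $J_3$ we use Lemma \ref{Lfar}(a), and lose at most $C\varepsilon|J_3|$.

We estimate the averages over $J_2$ of the other terms in Lemma \ref{Lmid}. The term $C\alpha r_i$ contributes $o(1)M$, and $C'\beta$ is negligible.

The differences $\sigma^i_{\lambda+v}-\sigma^i_\lambda$ vanish on $J_1$, so they may be summed over $J_1\cup J_2$ instead. On this set, the map $i\mapsto i+\lambda$ is injective for $\lambda\in V_0$. Hence the sum of the $s_{i+\lambda}$ differs from the sum of the $s_i$ by at most twice the number of sites in $J_3$. These terms contribute $O(\alpha|J_3|)$.

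To $L^1(u^i)$ we apply Lemma \ref{Ltel}, with the zero map in place of $A$. When the differences are summed over $J_2$, only terms $L^1_k(u^{j+v_k})$ survive for which exactly one of $j$ and $j+v_k$ is in $J_2$. If the other site is in $J_1$, the term is $O(\tau)$ and negligible. If the other site is in $J_3$, the term is $O(\varepsilon)$. The error terms $O(\varepsilon(\rho_i^R)^2)$ contribute $O(\varepsilon X)$ and negligible errors, by \eqref{chain}.

The total loss is at most $C\varepsilon X+o(1)M$. We now fix $\varepsilon$, small in comparison with $c_\kappa$, and obtain
\begin{equation}\label{step2}
\av\big((\Phi-\Delta)\one_{J_2\cup J_3}\big)\ge c'X+c'\av(G\one_{J_2})-o(1)M .
\end{equation}

\vspace{2mm}

{\em Step 3: the class $J_1$.} Sum Lemma \ref{Lcalm} over $J_1^+$, and apply Lemma \ref{Ltel} to $L^2$. The error terms are at most $C'\tau r_i^R$, and they contribute $o(1)M$. A site $i\pm v_k$ adjacent to $i\in J_1^+$ has sign $1$, so it lies in $J_1^+$ or in $J_2\cup J_3$. Therefore the terms which survive the telescoping are negligible.

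Interchanging the two sites of each member preserves $\Phi$, $r$ and $r^R$, and it maps $J_1^+$ onto $J_1^-$. Hence
\begin{equation}\label{step3}
\av\big((\Phi-\Delta)\one_{J_1}\big)=2\av\big((\Phi-\Delta)\one_{J_1^+}\big)\ge c'\av(G\one_{J_1^+})-o(1)M .
\end{equation}

\vspace{2mm}

{\em Step 4: rigidity.} Let $R''=R'+R$, and let $i$ be a site of sign $1$. We claim that
\begin{equation}\label{rig}
r_i\le C'\sum_{\|\lambda\|\le R'}G_{i+\lambda}+C'\big(\|A\|+r_i^{R''}\big)r_i^{R''},
\end{equation}
where terms with nonexistent sites are omitted. If $r_i^{R''}\ge c'$, the last term alone suffices. Otherwise, for small $c'$, the field $u^i$ is defined and small on the whole $R''$-patch. We then apply Theorem \ref{T3}(c) to $u^i-u_A$ and $\sigma^i$. As in the proof of Lemma \ref{Ltel}, the difference
$$\ell_v\big(S_\lambda(u^i-u_A),S_\lambda\sigma^i\big)-\ell_v\big(u^{i+\lambda}-u_A,\sigma^{i+\lambda}\big)$$
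is a smooth function of $u^i$ which vanishes at $u_A$ and has zero derivative at $0$. So it is bounded by the last term of \eqref{rig}. This proves the claim.

Average \eqref{rig} over the sites of sign $1$. The left side gives $M$. On the right, the terms $G_j$ with $j\in J_2\cup J_1^+$ give at most $C'Y$, and those with $j\in J_3$ give at most $C'|J_3|$. A term with $j\in J_1^-$ is at most $C'\tau$. It can occur only if the sign changes along a path of bounded length from $i$ to $j$, and a change of sign takes place outside $J_1$. So these terms are negligible.

The last term of \eqref{rig} gives at most $o(1)M+C'\av(r^2)$. On $J_1$ we have $r^2\le\tau r$. On $J_2$ we have $r\le\rho+3\alpha$, and so $r^2\le\rho^2+6\alpha r$. On $J_3$ we have $r^2\le1$. Altogether,
$$M\le C'(X+Y)+o(1)M .$$
Adding \eqref{step2} and \eqref{step3}, we conclude that
$$\av\Phi-\Delta\ge c'(X+Y)-o(1)M\ge\big(c'-o(1)\big)M .$$
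It remains to choose $\alpha$, $\beta$ and $\eta$ small enough.
\end{proof}

\vspace{2mm}

\noindent{\em Proof of Theorem} \ref{T1}. Let $K\in\mathcal U$. By \eqref{dens} and Theorem \ref{T4}, no periodic packing of congruent copies of $K$ has density greater than $\vol K/\Delta$. By Lemma \ref{Llat}, the lattice $\Lambda_K$ attains this density. Hence $\delta(K)=\delta_L(K)=\vol K/\Delta$.\qed

\vspace{3mm}

\noindent{\em Proof of Theorem} \ref{T2}. Suppose that a periodic packing has density $\vol K/\Delta$. By \eqref{dens} and Theorem \ref{T4}, $r_i=0$ for all sites. Starting from a site $i$ of sign $1$ and proceeding along the vectors of $V$, we see that the packing contains all bodies $g_i(K+x)$, $x\in\Lambda_K$. It has no further members, since these would increase the density. By Lemma \ref{Llat}, each member touches exactly $2|\A|=2d^2$ others.\qed

\section{Appendix}

The following count was used in the proofs of Lemma \ref{Lbases} and Theorem \ref{T3}. Recall that $\A_0$ consists of $v_0,\dots,v_d$ and the sums of two of these vectors.

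\begin{Lemma}\label{Lcount}
{\rm (a)} If $E\subset\R^d$ is a subspace of codimension $k\ge1$, then
$$|\A_0\setminus E|\ge d+1+\tfrac12k(k+1).$$

{\rm (b)} If $\chi:\Lambda\to\mathbb C^*$ is a nontrivial homomorphism, then $\chi(v)\ne1$ for at least $d+1$ vectors $v\in\A_0$.
\end{Lemma}

\begin{proof}
(a) Let $w_0,\dots,w_d$ be the images of $v_0,\dots,v_d$ in $\R^d/E$, and suppose that $p$ of them are nonzero. They span the quotient and have sum zero, so $p\ge k+1$. Let $N$ be the number of pairs of indices for which both vectors and their sum are nonzero. Then
$$|\A_0\setminus E|=p+p(d+1-p)+N=p(d+2-p)+N .$$
Choose a basis among the $w_l$. Any further nonzero $w_l$ is opposite to at most one basis vector. Hence
$$N\ge\tbinom k2+(p-k)(k-1)\ge\tfrac12k(k+1)-1 .$$
If $p\le d$, then $p(d+2-p)\ge2d\ge d+2$, and we are done.

If $p=d+1$, we need $N\ge\frac12k(k+1)$. For $k=d$, all pairs count, and equality holds. For $2\le k<d$, we have $p-k\ge2$, and the first bound for $N$ suffices. For $k=1$, it is enough to note that three nonzero numbers cannot be pairwise opposite.

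(b) Let $p\ge1$ of the values $\chi(v_0),\dots,\chi(v_d)$ differ from $1$. Then $\chi(v)\ne1$ for at least $p+p(d+1-p)\ge d+1$ vectors $v\in\A_0$.
\end{proof}

\end{document}
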